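\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{THEOREM}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The van der Waals Energy of Macroscopic Metallic Bodies]{The van der Waals Energy of \\ Macroscopic Metallic Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large pieces of jellium, at distances comparable to their sizes, as described by the many-body Schr\"odinger operator with Coulomb interactions. We prove that at every fixed electron density their dispersion energy converges to the value given by the non-retarded Lifshitz formula.
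\end{abstract}

\maketitle

\section{Introduction and Main Results}

In 1956 Lifshitz \cite{Lif} expressed the van der Waals attraction between macroscopic bodies in terms of their dielectric functions. When retardation is neglected, his formula gives the change in the zero-point energy of the classical charge oscillations of the bodies \cite{KNS}. The theory takes for granted that matter is a linear medium. Its microscopic justifications replace the atoms by harmonic oscillators \cite{RN}, or rest on diagrammatic expansions, as in the work \cite{BM} on the thermal force between plasmas. The rigorous results for the Coulomb Hamiltonian concern atoms and molecules. Lieb and Thirring \cite{LT2} proved a universal upper bound of the form $-Cd^{-6}$ at distance $d$, and the exact asymptotics for fixed atoms as $d\to\infty$ are given in \cite{MS,AS}. For extended Fermi systems, the random phase approximation has been justified in the mean-field regime \cite{BNPSS,CHN1}, and plasmons have been obtained from effective models \cite{Ben,CHN2,NY}. We know of no rigorous derivation of the Lifshitz formula from the Schr\"odinger equation for interacting electrons.

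Here we give such a derivation for metals in the jellium model, for arbitrary shapes and at any fixed density. For bodies of size $R$ at distances of order $R$, the predicted energy is of order one, against a total energy of order $R^3$. All orders in the coupling between the bodies contribute to it. We assume no spectral gap and nothing about the structure of the ground states.

Let $\Lambda_1,\dots,\Lambda_M\subset\R^3$, $M\geq2$, be bounded open sets with smooth boundaries and disjoint closures, and let $\Lambda$ be their union. Let $\rho_a\geq0$ be a non-zero bounded measurable function with compact support in $\Lambda_a$, and put $\rho=\sum_a\rho_a$. The body $a$ consists of a fixed positive background of density $\rho_{a,R}(x)=\rho_a(x/R)$ and of
$$
N_a=R^3\int\rho_a+O(R^2)
$$
electrons. These are kept in the container $R\Lambda_a$ by Dirichlet boundary conditions. The walls are at a distance of order $R$ from the background, and prevent the transfer of charge. The Hilbert space is $\cH=\bigotimes_a\bigwedge^{N_a}L^2(R\Lambda_a;\mathbb{C}^2)$. We write $j\in a$ if electron $j$ belongs to body $a$, and set
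$$
\mu_a=\sum_{j\in a}\delta_{x_j}-\rho_{a,R}\,,\qquad D(\mu,\nu)=\iint\frac{d\mu(x)\,d\nu(y)}{|x-y|}\,,\qquad D(\mu)=D(\mu,\mu)\,.
$$
In atomic units the Hamiltonian is $H_R=\sum_aH^{(a)}+V$, where
$$
H^{(a)}=-\frac12\sum_{j\in a}\Delta_j+\frac12\iint_{x\neq y}\frac{d\mu_a(x)\,d\mu_a(y)}{|x-y|}\,,\qquad V=\sum_{a<a'}D(\mu_a,\mu_{a'})\,.
$$

Let $E(R)$ be its ground state energy, and let $E^{\rm prod}(R)$ be the lowest energy of a product state $\Psi_1\otimes\cdots\otimes\Psi_M$. A product state may have arbitrary correlations inside each body, but different bodies interact only through their mean charge densities. Thus $E^{\rm prod}(R)$ contains the electrostatic and induction energies to all orders. The remainder $E(R)-E^{\rm prod}(R)$ is the dispersion, or van der Waals, energy.

To state the prediction, let $\h=L^2(\rho\,dx;\R^3)$, with inner product $(\cdot,\cdot)$. A displacement field $\xi\in\h$ creates the charge density $-\dv(\rho\xi)$. Define bounded operators $\Omega,\Omega_0\geq0$ on $\h$ by
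$$
(\xi,\Omega^2\xi)=D\big(\dv(\rho\xi)\big)\,,\qquad(\xi,\Omega_0^2\,\xi)=\sum_aD\big(\dv(\rho_a\xi)\big)\,.
$$
Their spectra are the classical plasma frequencies of the coupled and of the isolated bodies. The Lifshitz energy is
\begin{equation}\label{lif}
E^{\rm Lif}=\frac12\Tr\,(\Omega-\Omega_0)=\frac1{2\pi}\int_0^\infty\ln\det\Big(1+(\Omega^2-\Omega_0^2)(\Omega_0^2+\zeta^2)^{-1}\Big)\,d\zeta\,.
\end{equation}
Here $\Omega^2-\Omega_0^2$ is the dipole interaction between different bodies, and $(\Omega_0^2+\zeta^2)^{-1}$ is the polarizability of isolated bodies with the Drude dielectric function $\varepsilon(x,i\zeta)=1+4\pi\rho(x)/\zeta^2$. We check in Section~\ref{sec:pl} that the two expressions in \eqref{lif} are finite, equal and strictly negative.

\begin{Theorem}\label{thm}
The dispersion energy satisfies
$$
\lim_{R\to\infty}\big(E(R)-E^{\rm prod}(R)\big)=E^{\rm Lif}\,.
$$
\end{Theorem}

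The limit includes all multipoles, all multiple scatterings and, for $M\geq3$, the non-additive forces. For two balls of radii $r_1,r_2$ and equal constant density $\rho$, it behaves like $-\frac14\sqrt{12\pi\rho}\,r_1^3r_2^3\,d^{-6}$ when the distance $d$ is large, in agreement with London's law.

Theorem~\ref{thm} gives no rate of convergence, and it does not evaluate the electrostatic part of the interaction. That part depends on the surface dipole layers of the bodies, and we do not claim that it is small, even for neutral bodies. If $M=2$ and one body is neutral and spherical, however, it has a sign. Take the product of two ground states and average the first one over rotations. By Newton's theorem the average of $\langle V\rangle$ vanishes, so $E^{\rm prod}(R)$ is at most the sum of the two ground state energies. This gives a macroscopic counterpart of the bound in \cite{LT2}, with the Lifshitz constant.

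\begin{corollary}
Let $M=2$, let $\Lambda_1$ be a ball, and let $\rho_1$ be radial about its center. If $R\to\infty$ with $N_1=R^3\int\rho_1$, then
$$
\limsup\big(E(R)-\inf{\rm spec}\,H^{(1)}-\inf{\rm spec}\,H^{(2)}\big)\leq E^{\rm Lif}<0\,.
$$
\end{corollary}

Our result has an analogue in Seiringer's treatment of the mean-field Bose gas \cite{S}. There, the order one term in the energy is the zero-point energy of oscillators made of number-conserving operators, whose commutators are canonical up to errors. The errors are controlled using the positive type of the interaction, and using the eigenvalue equation with one particle singled out. We use these two devices in our a priori bounds. We work with the long-wavelength charge and current fluctuations as the oscillators, and with the size of the bodies in place of the mean-field parameter.

At fixed density we cannot show that the errors are small as operators. We show instead that they are small at non-zero frequencies (Section~\ref{sec:resp}). The fluctuations at frequencies near zero are then suppressed by a variational interpolation between $E(R)$ and $E^{\rm prod}(R)$ (Section~\ref{sec:en}). This last step combines the approximating Hamiltonian method \cite{Bjr} with the coupling constant integration of response functions used in \cite{LP}.

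\section{Preliminaries}

Throughout, $R$ is large, test functions are real, and $C,c>0$ denote constants independent of $R$ and of the lengths $r,h$ below. We write $p_j=-i\nabla_j$, $x_{ij}=x_i-x_j$, $G(x)=1/|x|$ and $\mu=\sum_a\mu_a$. Wave functions are extended by zero outside the containers.

Fix a smooth radial function $\eta\geq0$ with $\int\eta=1$, positive exactly on $|x|<1$, and such that $\sqrt\eta$ is smooth. Let $\eta_r=r^{-3}\eta(\cdot/r)$ and
$$
u_r=G-G*\eta_r\,,\qquad v=G*\eta*\eta\,,\qquad u=G-v\,.
$$
By Newton's theorem $u_r\geq0$, $\int u_r\leq Cr^2$, and $u_r\geq cG$ for $|x|\leq r/2$. Likewise $0\leq u\leq G$, $u\geq cG$ for $|x|\leq1$, and $u=0$ for $|x|\geq2$.

The charge fluctuations are
$$
X(f)=R^{-1/2}\int f(x/R)\,d\mu(x)\,.
$$
For $a<a'$, extend $G(x-y)$ from $\overline\Lambda_a\times\overline\Lambda_{a'}$ to a smooth periodic function on $\R^6$, and expand it in a real Fourier series. After multiplication by cutoff functions this gives
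\begin{equation}\label{fact}
V=\sum_\beta X(f_\beta)X(g_\beta)\,.
\end{equation}
The smooth functions $f_\beta,g_\beta$ are independent of $R$, are supported in a fixed ball, and have summable $C^2$ norms. Each of them vanishes on all but one of the $\Lambda_a$, and this set is different for $f_\beta$ and $g_\beta$.

Let $(e_\alpha)_{\alpha\in\cI_0}$ list all the $f_\beta$ and $g_\beta$, and let $(e_\alpha)_{\alpha\in\cI_1}$ list the differences $f_\beta-g_\beta$. With $X_\alpha=X(e_\alpha)$ we have $2V=\sum_{\cI_0}X_\alpha^2-\sum_{\cI_1}X_\alpha^2$. We shall need estimates for the Hamiltonians
\begin{equation}\label{defH}
H=\sum_aH^{(a)}+Q\,,\qquad Q=\theta V+\frac t2\sum_{\alpha\in\cI_\theta}X_\alpha^2+\sum_\alpha\lambda_\alpha X_\alpha\,,
\end{equation}
where $\theta\in\{0,1\}$ and $t\in[0,1]$ are fixed. The real numbers $\lambda_\alpha$ may depend on $R$, subject to $\sup_\alpha|\lambda_\alpha|\leq CR^{3/2}$. Note that
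$$
Q=\sum_\alpha\big(\tfrac12s_\alpha X_\alpha^2+\lambda_\alpha X_\alpha\big)
$$
with $|s_\alpha|\leq1$. Since $|X_\alpha|\leq CR^{5/2}$, we have for all configurations and $i\neq j$
\begin{equation}\label{Qb}
|\nabla_iQ|\leq CR\,,\qquad|\nabla_i\nabla_iQ|\leq C\,,\qquad|\nabla_i\nabla_jQ|\leq CR^{-3}\,.
\end{equation}

The operator $H$ has compact resolvent, and its domain is that of the Dirichlet Laplacian. Let $E$ be its ground state energy, $K=H-E$, and $\Psi$ any normalized ground state. We denote expectations in $\Psi$ by $\langle\,\cdot\,\rangle$. For a real Lipschitz function $Z$ of the positions, the eigenvalue equation gives
\begin{equation}\label{ims}
\langle Z\Psi|K|Z\Psi\rangle=\frac12\sum_j\big\langle|\nabla_jZ|^2\big\rangle\,.
\end{equation}

The first lemma bounds the quantities
$$
T=\frac12\sum_jp_j^2\,,\qquad U=\sum_{i<j}u(x_{ij})\,,\qquad W=R^3+\sum_aD(\eta*\mu_a)\,,
$$
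and the number $n(z)$ of electrons within distance $4$ of $z$. It corresponds to Lemmas~1 and~2 of \cite{S}.

\begin{Lemma}\label{lem:en}
For $f$ supported in a fixed ball, and all configurations,
\begin{equation}\label{pt}
|X(f)|\leq C\|f\|_{C^1}W^{1/2}\,,\qquad\|n\|_2+\|n\|_\infty\leq CW^{1/2}\,.
\end{equation}
There is a product state in which $\sum_aH^{(a)}$ and $W$ have expectations at most $CR^3$. Moreover, $|E|\leq CR^3$ and
\begin{equation}\label{glob}
T+U+W\leq C(K+R^3)\,,\qquad\langle W^2\rangle\leq CR^6\,.
\end{equation}
\end{Lemma}

\begin{proof}
Replacing $\mu$ by $\eta*\mu$ changes $X(f)$ by at most $CR^{3/2}\|\nabla f\|_\infty$. The resulting expression is bounded by $C\|\nabla f\|_2D(\eta*\mu)^{1/2}$. Next,
$$
n\leq1_{\{|x|\leq6\}}*\eta*\eta*\big(\mu+\rho(\cdot/R)\big)\,,\qquad\|\eta*\eta*\mu_a\|_2^2\leq CD(\eta*\mu_a)\,.
$$
This proves \eqref{pt}.

We split $G=v+u$ and use Newton's theorem between different bodies. This gives
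$$
\sum_aH^{(a)}+\theta V=T+U+\frac{1-\theta}2\sum_aD(\eta*\mu_a)+\frac\theta2D(\eta*\mu)+O(R^3)\,.
$$
The function $\eta*\mu_a$ is obtained from $\eta*\mu$ by multiplication with a smooth cutoff on the scale $R$. By Sobolev's inequality this multiplication is bounded on $\dot H^1(\R^3)$ uniformly in $R$, so $D(\eta*\mu_a)\leq CD(\eta*\mu)$ by duality. The second term of $Q$ in \eqref{defH} is non-negative, and the third is at most $CR^{3/2}W^{1/2}$ in absolute value. Hence
\begin{equation}\label{low}
H\geq c\,(T+U+W)-CR^3\,.
\end{equation}

Lieb's variational principle \cite{L} states that
$$
\inf{\rm spec}\,H^{(a)}\leq\tfrac12\Tr p^2\gamma+\tfrac12D(\varrho_\gamma-\rho_{a,R})
$$
for every one-particle density matrix $0\leq\gamma\leq1$ on $R\Lambda_a$ with trace $N_a$ and density $\varrho_\gamma$. We take the mixture of the coherent states $e^{iqx}\sqrt\eta(x-y)$ that fills the Fermi ball of density $\ell\rho_{a,R}(y)$ at each $y$, where $\ell=1+O(R^{-1})$ fixes the trace. Then $\varrho_\gamma=\ell\,\eta*\rho_{a,R}$, and both terms are $O(R^3)$. By \eqref{low} for $Q=0$, a product of ground states of the $H^{(a)}$ therefore has the stated properties. Since $|Q|\leq CW$, we get $|E|\leq CR^3$ and the first bound in \eqref{glob}.

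Finally, let $\mathcal E_a=\nabla G*\eta*\mu_a$, so that $\|\mathcal E_a\|_2^2\leq4\pi W$. For $j\in a$ we have $\nabla_jW=2\eta*\mathcal E_a(x_j)$, whence $|\nabla_jW^{1/2}|\leq C$. Apply the first bound in \eqref{glob} to $W^{1/2}\Psi$ and use \eqref{ims}. The result is $\langle W^2\rangle\leq CR^3(1+\langle W\rangle)\leq CR^6$.
\end{proof}

Let $S_i=\sum_{j\neq i}|x_{ij}|^{-1}1_{\{|x_{ij}|\leq4\}}$. The number of pairs within distance $4$ is at most $C\|n\|_2^2$, so $\sum_i\langle S_i\rangle\leq CR^3$.

We now single out one electron, which we label $1$. Let $\cH'\supset\cH$ be the space obtained by dropping the antisymmetry between this electron and the others. The operator $K=H-E$ acts on $\cH'$, and \eqref{ims} remains valid there, but $K$ need not be positive on $\cH'$.

\begin{Lemma}\label{lem:one}
Let $1\in a$, and let $\Sigma\subset\Lambda_a$ be compact. Then
$$
K\geq\tfrac12p_1^2+cS_1-C
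$$
as quadratic forms on the functions in $\cH'$ supported in $\{x_1\in R\Sigma\}$.
\end{Lemma}

The proof averages the position of one particle isotropically. For classical Coulomb gases this device goes back to Lieb and is developed in \cite{Th}.

\begin{proof}
In this proof $j$ runs over the other electrons of body $a$. Write $H=\frac12p_1^2+\phi(x_1)+H''$, where $H''$ is given by \eqref{defH} with electron $1$ left out. Then $\phi(x)=\sum_jG(x-x_j)+\phi_0(x)$ is defined for all $x\in\R^3$. Uniformly in the other positions, $|\phi_0|\leq CR^2$ and $\Delta\phi_0\leq C$. Since $\eta_r*\phi_0-\phi_0=u_r*\Delta\phi_0/4\pi$,
\begin{equation}\label{newt}
(\eta_r*\phi-\phi)(x_1)\leq Cr^2-\sum_ju_r(x_{1j})\,.
\end{equation}

Choose compact sets $\Sigma',\Sigma''\subset\Lambda_a$ with $\Sigma\subset{\rm int}\,\Sigma'$ and $\Sigma'\subset{\rm int}\,\Sigma''$. Choose a smooth $P\geq0$ that vanishes on $\Sigma'$, is at least $1$ outside $\Sigma''$, and equals $|x|^2$ for large $|x|$. Consider
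$$
H'=H+\kappa R^2P(x_1/R)\,,
$$
with $x_1$ now ranging over all of $\R^3$ and subject to no symmetry condition. Let $E'$ be its ground state energy and $\Phi$ a normalized ground state. We claim that $E\leq E'+C$ for a suitable constant $\kappa$.

A wave packet of width of order $R$ in $R\Sigma'$ shows that $E'\leq\inf{\rm spec}\,H''+CR^2$. As $\phi\geq-CR^2$, the expectation of $P(x_1/R)$ in $\Phi$ is at most $C/\kappa$. We fix $\kappa$ so that $x_1\in R\Sigma''$ with probability at least $3/4$.

A translation of $\Phi$ in $x_1$ cannot lower the energy. Averaging the translation with $\eta_r$, and using \eqref{newt} and $\Delta P\leq C$, we find $\sum_j\langle\Phi|u_r(x_{1j})|\Phi\rangle\leq Cr^2$. The expected number of $j$ with $|x_{1j}|\leq r/2$ is thus at most $Cr^3$. Fix $s>0$, independent of $R$, such that the expected number with $|x_{1j}|\leq4s$ is at most $1/4$.

Let $0\leq\vartheta\leq1$ be smooth, with $\vartheta(x)=0$ for $|x|\leq s$ and $\vartheta(x)=1$ for $|x|\geq2s$. Put
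$$
Z_z=\sqrt{\eta_s}(x_1-z)\prod_j\vartheta(x_j-z)
$$
for those $z$ for which the closed ball of radius $s$ about $z$ lies in $R\Lambda_a$. In the state $Z_z\Phi$, electron $1$ is the only one in this ball. The terms in its antisymmetrization have disjoint supports, so antisymmetrization does not change its Rayleigh quotient. By $H\leq H'$ and the analogue of \eqref{ims} for $\Phi$,
$$
(E-E')\|Z_z\Phi\|^2\leq\tfrac12\big\langle\Phi\big|\,|\nabla Z_z|^2\,\big|\Phi\big\rangle\,.
$$
The integral over $z$ of the right side is at most $Cs^{-2}$, while $\int\|Z_z\Phi\|^2dz\geq1/2$ by the choice of $\kappa$ and $s$. This proves the claim.

It follows that $K\geq-C$ on functions supported in $\{x_1\in R\Sigma'\}$. Put electron $1$ in the state $\sqrt{\eta_8}(\cdot-x)$ with $x\in R\Sigma$. This gives $H''+\eta_8*\phi(x)\geq E-C$ as an operator inequality for the other electrons. Therefore
$$
K\geq\tfrac12p_1^2+(\phi-\eta_8*\phi)(x_1)-C
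$$
for $x_1\in R\Sigma$, and \eqref{newt} completes the proof.
\end{proof}

Lemma~\ref{lem:one} controls the ground state at short distances. Let $(\tau_y\psi)(x)=\psi(x+y)$ and
$$
m_r(p)=1-\int\eta_r(y)\tau_y\,dy=1-\widehat\eta(rp)\,,\qquad0\leq m_r(p)\leq\min\{2,r^2p^2/2\}\,.
$$

\begin{Lemma}\label{lem:short}
Let $\chi\in C_c^\infty(\Lambda)$ with $0\leq\chi\leq1$, and put $\chi_i=\chi(x_i/R)$. For $0<r\leq4$ and $0<h\leq1/2$,
\begin{gather}
\sum_i\|m_r(p_i)p_i\chi_i\Psi\|^2+\sum_{i\neq j}\big\langle\chi_i^2\,|x_{ij}|^{-1}1_{\{|x_{ij}|\leq r\}}\big\rangle\leq CR^3r^2\,,\label{sh1}\\
\sum_{i\neq j}\Big\langle\chi_i^2\,\frac{1_{\{|x_{ij}|\leq4\}}}{(|x_{ij}|+h)^3}\Big\rangle+\sum_i\Big\langle\chi_i^2\Big(\sum_{j\neq i}\frac{1_{\{|x_{ij}|\leq2\}}}{|x_{ij}|+h}\Big)^2\Big\rangle\leq CR^3|\ln h|\,.\label{sh2}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\Xi=\chi_1\Psi$. Then $K\Xi=\frac12[p_1^2,\chi_1]\Psi$, so $\|K\Xi\|+\|p_1\Xi\|\leq C(1+\|p_1\Psi\|)$. With $\tau_y$ acting on $x_1$ and $|y|\leq8$,
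\begin{multline*}
\langle(1-\tau_y)\Xi|K|(1-\tau_y)\Xi\rangle\\=\langle\Xi|\phi(x_1-y)-\phi(x_1)|\Xi\rangle+2\re\langle(1-\tau_y)\Xi|K\Xi\rangle\,.
\end{multline*}
We average over $y$ with $\eta_r$, $r\leq8$, and apply Lemma~\ref{lem:one} on the left and \eqref{newt} on the right. With $m=m_r(p_1)$ this yields
$$
\langle\Xi|mp_1^2|\Xi\rangle+\sum_{j\neq1}\langle\chi_1^2u_r(x_{1j})\rangle\leq Cr^2+C\langle\Xi|m|\Xi\rangle+2\|m\Xi\|\,\|K\Xi\|\,.
$$
Since $m^2\leq r^2mp_1^2/2$, the last term is at most $\frac12\langle\Xi|mp_1^2|\Xi\rangle+r^2\|K\Xi\|^2$. Hence the left side is bounded by $Cr^2(1+\|p_1\Psi\|^2)$. Summing over the electrons and using $\langle T\rangle\leq CR^3$, we obtain \eqref{sh1}.

The bound on the first term in \eqref{sh2} follows from \eqref{sh1} by a dyadic decomposition. For the second, let $g(x)$ be $(|x|+h)^{-1/2}$ times a smooth cutoff that equals $1$ for $|x|\leq2$ and vanishes for $|x|\geq4$. Apply Lemma~\ref{lem:one} and \eqref{ims} with $Z=\chi_1(\sum_{j\neq1}g(x_{1j})^2)^{1/2}$. This gives
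$$
\langle Z^2S_1\rangle\leq C\langle S_1\rangle+C\sum_{j\neq1}\big\langle\chi_1^2|\nabla g(x_{1j})|^2\big\rangle\,.
$$
After summation over the electrons, the left side dominates the second term in \eqref{sh2}, and the right side is at most $CR^3|\ln h|$.
\end{proof}

\section{The Plasma Oscillators}\label{sec:pl}

The current that belongs to $X(f)$ is $Y(f)=i[H,X(f)]$. Both operators conserve the number of electrons in each body. Their commutator is
\begin{equation}\label{ccr}
-i[X(f),Y(g)]=\sum_j\nabla_jX(f)\cdot\nabla_jX(g)=(\nabla f,\nabla g)+R^{-5/2}X(\nabla f\cdot\nabla g)\,,
\end{equation}
and by Lemma~\ref{lem:en} the last term is of order $R^{-1}$ in the ground state. So $X$ and $Y$ are almost canonical, like the operators $b_p$ of \cite{S}.

To identify their frequencies, put $\Omega_1=\Omega$ and
$$
A_\theta=\sum_{\alpha\in\cI_\theta}|\nabla e_\alpha)(\nabla e_\alpha|\,,\qquad\Gamma_{\theta,t}=\Omega_\theta^2+tA_\theta\geq0\,.
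$$
The expansion that led to \eqref{fact} also gives $\Omega_1^2-\Omega_0^2=A_0-A_1$. Therefore
\begin{equation}\label{gam}
\Gamma_{\theta,t}=\Omega_0^2+\sum_\alpha s_\alpha|\nabla e_\alpha)(\nabla e_\alpha|\,,\qquad\Gamma_{0,1}=\Gamma_{1,1}\,.
\end{equation}
For $f\in C_c^\infty(\Lambda)$ define a function $Lf$ on $\Lambda$ by
$$
Lf=-G*\dv(\rho_a\nabla f)+\sum_\alpha s_\alpha(\nabla e_\alpha,\nabla f)\,e_\alpha\quad\text{on }\Lambda_a\,.
$$
Since $\nabla\nabla G*$ is bounded on $L^5(\R^3)$ by the Calder\'on--Zygmund theorem, $Lf\in W^{1,5}(\Lambda)$. By \eqref{gam}, $\nabla Lf=\Gamma_{\theta,t}\nabla f$ in $\h$.

Following Pines and Bohm \cite{PB}, we compute the second time derivative of the charge. With $F(x)=R^{-1/2}f(x/R)$ and $F''$ its Hessian,
$$
[H,[H,X(f)]]=\sum_j\Big(-p_j\cdot F''(x_j)p_j+\tfrac14\Delta^2F(x_j)+\nabla F(x_j)\cdot\nabla_j(H-T)\Big)\,.
$$
For an even kernel $w$ let $k_w(x,y)=(\nabla F(x)-\nabla F(y))\cdot\nabla w(x-y)$. The Coulomb energy of body $a$ contributes
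$$
\iint\rho_{a,R}(x)\nabla F(x)\cdot\nabla G(x-y)\,dx\,d\mu_a(y)+\frac12\iint_{x\neq y}k_G\,d\mu_a\,d\mu_a
$$
to the last term, and the contribution of $Q$ follows from \eqref{ccr}. Splitting $k_G=k_u+k_v$, we arrive at
\begin{equation}\label{eom}
K^2X(f)\Psi=X(Lf)\Psi+\Pi\Psi\,,
\end{equation}
where
\begin{equation}\label{pi}
\Pi=Z_0+\frac12\sum_a\iint k_v\,d\mu_a\,d\mu_a+\sum_{i<j}k_u(x_i,x_j)-\sum_jp_j\cdot F''(x_j)p_j
\end{equation}
and, up to an additive constant,
\begin{multline*}
Z_0=\sum_j\Big(\tfrac14\Delta^2F(x_j)-\int k_u(x_j,y)\rho(y/R)\,dy\Big)\\+R^{-5/2}\sum_\alpha(s_\alpha X_\alpha+\lambda_\alpha)X(\nabla f\cdot\nabla e_\alpha)\,.
\end{multline*}
To justify \eqref{eom}, note that $KX(f)\Psi=-iY(f)\Psi$ is in the form domain of $K$, because $F$ vanishes near the walls. The identity holds in the sense of distributions, and its right side is in $L^2$ by Hardy's inequality. Hence $X(f)\Psi$ is in the domain of $K^2$.

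We close this section with the zero-point energy of the oscillators. Let $\mathcal G=(\Gamma_{\theta,t}+\zeta^2)^{-1}$. The integral representation of the square root gives
$$
\Gamma_{\theta,1}^{1/2}-\Omega_\theta=\frac2\pi\int_0^\infty\!\!\int_0^1\zeta^2\,\mathcal GA_\theta\mathcal G\,dt\,d\zeta\geq0\,.
$$
Since $\int_0^\infty2\zeta^2(\omega^2+\zeta^2)^{-2}d\zeta=\int_0^\infty(\omega^2+\zeta^2)^{-1}d\zeta$, it follows that
\begin{equation}\label{tr}
\frac12\Tr\big(\Gamma_{\theta,1}^{1/2}-\Omega_\theta\big)=\frac1{2\pi}\sum_{\alpha\in\cI_\theta}\int_0^1\!\!\int_0^\infty\big(\nabla e_\alpha,(\Gamma_{\theta,t}+\zeta^2)^{-1}\nabla e_\alpha\big)\,d\zeta\,dt\,.
\end{equation}
As $\Gamma_{\theta,t}\geq t|\nabla e_\alpha)(\nabla e_\alpha|$, the integrand is at most
\begin{equation}\label{dom}
\min\big\{t^{-1},\,C\|\nabla e_\alpha\|_\infty^2\,\zeta^{-2}\big\}\,.
\end{equation}
The $\zeta$-integral of \eqref{dom} is $C\|\nabla e_\alpha\|_\infty t^{-1/2}$, which is summable in $\alpha$ and integrable in $t$. So \eqref{tr} is finite, and $\Omega-\Omega_0$ is trace class by \eqref{gam}.

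The sum over $\alpha$ and the integral over $t$ in \eqref{tr} give $\ln\det(1+A_\theta(\Omega_\theta^2+\zeta^2)^{-1})$. Subtracting the case $\theta=1$ from the case $\theta=0$ proves the second equality in \eqref{lif}. The self-adjoint operator $(\Omega_0^2+\zeta^2)^{-1/2}(\Omega^2-\Omega_0^2)(\Omega_0^2+\zeta^2)^{-1/2}$ is non-zero, and it is traceless because it only connects different bodies. Hence $E^{\rm Lif}<0$, since $\ln(1+x)<x$ for $x\neq0$.

\section{Proof of Theorem~\ref{thm}: The Response Function}\label{sec:resp}

The energy bounds suggest that $\Pi$ is of order $R^{1/2}$. The next lemma shows that it nevertheless induces almost no transitions of finite, non-zero energy.

\begin{Lemma}\label{lem:pi}
Let $f\in C_c^\infty(\Lambda)$. Then $\Pi=\Pi_1+\Pi_2$ with
$$
\|K^{1/2}\Pi_1\Psi\|^2+\|(K+1)^{-1/2}\Pi_2\Psi\|^2\leq CR^{-1/2}\ln R\,.
$$
\end{Lemma}

\begin{proof}
Put $h=R^{-3/4}$, so that $Rh^2=R^{-2}h^{-2}=R^{-1/2}$. In Lemma~\ref{lem:short} choose $\chi=1$ on a neighborhood of $\supp f$. We treat the four terms in \eqref{pi} in turn, using $|F''|\leq CR^{-5/2}$.

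\medskip
{\it The term $Z_0$.} We have
\begin{equation}\label{ku}
|k_u(x,y)|+|x-y|\,|\nabla_xk_u(x,y)|\leq CR^{-5/2}\chi(x/R)^2\,\frac{1_{\{|x-y|\leq2\}}}{|x-y|}\,.
\end{equation}
Together with \eqref{pt} and $\sum_j|\nabla_jX(g)|^2\leq C\|\nabla g\|_\infty^2$, this gives $\sum_j|\nabla_jZ_0|^2\leq CR^{-5}W$. By \eqref{ims}, $\|K^{1/2}Z_0\Psi\|^2\leq CR^{-2}$. We include $Z_0$ in $\Pi_1$.

\medskip
{\it The long-range term.} This is a commutator estimate of the kind used in \cite{Ser}, and we give a direct proof. Let $Z=\frac12\iint k_v\,d\mu_a\,d\mu_a$. For $j\in a$ we have $\nabla_jZ=\nabla\psi(x_j)$, where $\psi(x)=\int k_v(x,y)\,d\mu_a(y)$. With $\omega(q)=q\,\widehat\eta(q)^2/|q|^2$,
$$
|\widehat\psi(q')|\leq C\int|\widehat{\nabla F}(q'-q)|\,|\omega(q')-\omega(q)|\,|\widehat\mu_a(q)|\,dq\,.
$$
Write $[q]=1+|q|$. The vector $q'/|q'|^2-q/|q|^2$ has length $|q'-q|/(|q'||q|)$, and $\widehat\eta$ is a Schwartz function. Therefore
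$$
[q']^2|q'|\,|\omega(q')-\omega(q)|\leq C\,|q'-q|\,[q'-q]^7\,|q|^{-1}[q]^{-2}\,.
$$
Since $\int|\widehat{\nabla F}(q)|\,|q|[q]^7dq\leq CR^{-5/2}$, Young's inequality gives
$$
\|\nabla\psi\|_{H^2}^2\leq CR^{-5}\int\frac{|\widehat\mu_a(q)|^2}{|q|^2[q]^4}\,dq\leq CR^{-5}\big(D(\eta*\mu_a)+\|\mu_a\|_{H^{-2}}^2\big)\,.
$$
Sobolev's inequality on unit cubes shows that
$$
\sum_j|g(x_j)|\leq C\|n\|_2\|g\|_{H^2}\,,\qquad\sum_j|g(x_j)|^2\leq C\|n\|_\infty\|g\|_{H^2}^2\,.
$$
By \eqref{pt}, the first bound gives $\|\mu_a\|_{H^{-2}}^2\leq CW$, and the second then gives $\sum_j|\nabla_jZ|^2\leq CR^{-5}W^{3/2}$. By \eqref{ims} and \eqref{glob}, $\|K^{1/2}Z\Psi\|^2\leq CR^{-1/2}$. This term also goes into $\Pi_1$.

\medskip
{\it The short-range term.} With a smooth cutoff on the scale $h$, split $\sum_{i<j}k_u(x_i,x_j)$ into $Z_>+Z_<$. The pairs in $Z_>$ have $|x_{ij}|\geq h$, and those in $Z_<$ have $|x_{ij}|\leq2h$. By \eqref{ku},
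$$
|\nabla_iZ_>|\leq CR^{-5/2}h^{-1}\chi_i\sum_{j\neq i}\frac{1_{\{|x_{ij}|\leq2\}}}{|x_{ij}|+h}\,.
$$
Hence $\|K^{1/2}Z_>\Psi\|^2\leq CR^{-2}h^{-2}|\ln h|$ by \eqref{ims} and \eqref{sh2}. For $\Phi\in\cH$ in the form domain, Schwarz's inequality, \eqref{sh1} and \eqref{glob} give
\begin{equation}\label{bad}
|\langle\Phi|Z_<|\Psi\rangle|^2\leq CR^{-5}\langle\Phi|U|\Phi\rangle\,R^3h^2\leq CRh^2\langle\Phi|K+1|\Phi\rangle\,.
\end{equation}
We put $Z_>$ into $\Pi_1$ and $Z_<$ into $\Pi_2$.

\medskip
{\it The kinetic term.} Write
$$
p\cdot F''p=p\cdot F''p\,m_h(p)+p\cdot F''p\,\widehat\eta(hp)\,.
$$
The operator $m_h(p)$ moves supports by at most $h$, so in the first term we may replace $\Psi$ by $\chi_j\Psi$. By \eqref{sh1}, the sum over $j$ of these terms obeys \eqref{bad} with $T$ in place of $U$. It goes into $\Pi_2$.

The second term goes into $\Pi_1$. Letting the derivatives fall on $\eta_h$, we find
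\begin{equation}\label{avg}
\sum_jp_j\cdot F''(x_j)p_j\,\widehat\eta(hp_j)=CR^{-5/2}h^{-5}\int_{|y|\leq h}B_y\,dy\,,\qquad B_y=\sum_jb_j\,.
\end{equation}
Here $b=\sigma\tau_y$, and $\sigma$ is a real smooth function, depending on $y$ and supported in $R\supp f$, with $|\sigma|\leq1$ and $|\nabla\sigma|\leq1/R$. Both $B_y$ and $B_y^\dagger$ preserve the domain of $H$. Since $K\geq0$ on $\cH$,
\begin{equation}\label{dc}
\|K^{1/2}B_y\Psi\|^2\leq\|K^{1/2}B_y\Psi\|^2+\|K^{1/2}B_y^\dagger\Psi\|^2=\big\langle[B_y^\dagger,[H,B_y]]\big\rangle\,.
\end{equation}
We claim that the average of \eqref{dc} over $|y|\leq h$ is at most $CR^3h^2|\ln h|$. By Schwarz's inequality, this bounds the contribution of \eqref{avg} by $CR^{-2}h^{-2}|\ln h|$ and finishes the proof.

The symmetric part of $[b^\dagger,[p^2,b]]$ is $|\nabla\sigma(x)|^2+|\nabla\sigma(x-y)|^2$. So $T$ contributes at most $CR\leq CR^3h^2$ to \eqref{dc}.

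For a multiplication operator $Z$, let $\delta_iZ$ be its change under $x_i\mapsto x_i+y$. For a function of one variable let $\delta^2Z(x)=Z(x+y)+Z(x-y)-2Z(x)$. Direct computation gives
\begin{align}
[b_j^\dagger,[Z,b_i]]&=b_j^\dagger(\delta_i\delta_jZ)\,b_i\qquad(i\neq j)\,,\label{off}\\
[b_i^\dagger,[Z,b_i]]&=\sigma(x_i)^2\,\delta^2Z(x_i)+\big(\sigma(x_i)^2-\sigma(x_i-y)^2\big)\big(Z(x_i)-Z(x_i-y)\big)\,,\label{diag}
\end{align}
where the other variables are fixed in \eqref{diag}. The difference of the squares of $\sigma$ is at most $2hR^{-1}\chi_i^2$. By \eqref{Qb}, $Q$ therefore contributes at most $CR^3h^2$. In the Coulomb energy of body $a$ we split $G=v+u$.

For $v$, the potential felt by electron $i$ has first and second derivatives bounded by $C+C\int_{|z-x_i|\leq2}|\mathcal E_a(z)|\,dz$ within distance $1$ of $x_i$. The sum of the terms \eqref{diag} is thus at most
$$
Ch^2\big(R^3+\|n\|_2\|\mathcal E_a\|_2\big)\leq Ch^2W\,.
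$$
The kernel in \eqref{off} is $-\delta^2v(x_{ij})$. Its Fourier transform $2(1-\cos qy)\widehat v(q)$ lies between $0$ and $4\pi h^2\widehat\eta(q)^2$. We may therefore add the terms $i=j$ and use positive type, which gives
$$
-\sum_{i\neq j\in a}\langle b_j\Psi|\delta^2v(x_{ij})|b_i\Psi\rangle\leq4\pi h^2\sum_{i,j\in a}\langle b_j\Psi|\eta*\eta(x_{ij})|b_i\Psi\rangle\leq Ch^2\big\langle\|n\|_2^2\big\rangle\,.
$$
The last step is Schwarz's inequality. Both contributions of $v$ have expectation at most $CR^3h^2$.

For $u$, the background potential $u*\rho_{a,R}$ has first differences $O(h)$, and second differences bounded by $C\|\delta^2u\|_1\leq Ch^2|\ln h|$. Its contribution is as claimed. By Schwarz's inequality in \eqref{off}, the pairs contribute at most
$$
C\sum_{i\neq j}\Big\langle\chi_i^2\Big(|\delta^2u(x_{ij})|+|\delta^2u(x_{ij}-y)|+h\,|u(x_{ij})-u(x_{ij}-y)|\Big)\Big\rangle\,.
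$$
For $|x_{ij}|\geq4h$, the expression in parentheses is at most $Ch^2|x_{ij}|^{-3}1_{\{|x_{ij}|\leq4\}}$ by Taylor's formula. For $|x_{ij}|\leq4h$, its average over $|y|\leq h$ is at most $C/|x_{ij}|$ by Newton's theorem. The claim now follows from \eqref{sh1} and \eqref{sh2}.
\end{proof}

We can now determine the response at imaginary frequency,
$$
\cR(g,\zeta)=\Big\langle X(g)\Psi\Big|\frac{2K}{K^2+\zeta^2}\Big|X(g)\Psi\Big\rangle\,.
$$

\begin{Lemma}\label{lem:resp}
For $g\in W^{1,5}(\Lambda)$, $\zeta>0$, and any choice of the ground states $\Psi$ of \eqref{defH},
$$
\lim_{R\to\infty}\cR(g,\zeta)=\big(\nabla g,(\Gamma_{\theta,t}+\zeta^2)^{-1}\nabla g\big)\,.
$$
\end{Lemma}

\begin{proof}
Let $\varrho$ be the electron density of $\Psi$, and $\varrho_R(x)=\varrho(Rx)$. The Lieb--Thirring inequality $\int\varrho^{5/3}\leq C\langle T\rangle$ \cite{LT1} shows that $\varrho_R$ is bounded in $L^{5/3}$. For smooth $f$, Lemma~\ref{lem:en} gives $\int(\varrho_R-\rho)f=R^{-5/2}\langle X(f)\rangle=O(R^{-1})$. Hence $\varrho_R\to\rho$ weakly in $L^{5/3}$.

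Put $Jg=(2K)^{1/2}X(g)\Psi$. By \eqref{ims},
\begin{equation}\label{iso}
\|Jg\|^2=\int\varrho_R|\nabla g|^2\;\longrightarrow\;(\nabla g,\nabla g)\,.
\end{equation}
The equality extends from smooth functions to $W^{1,5}(\Lambda)$ by density, since $K^{1/2}$ is closed. The convergence holds because $|\nabla g|^2\in L^{5/2}$.

Apply $(2K)^{1/2}(K^2+\zeta^2)^{-1}$ to \eqref{eom}. By Lemma~\ref{lem:pi},
\begin{equation}\label{int}
\big\|Jf-(K^2+\zeta^2)^{-1}J(Lf+\zeta^2f)\big\|\to0\qquad\text{for }f\in C_c^\infty(\Lambda)\,.
\end{equation}
Let $\mathfrak g$ be the closure in $\h$ of the gradients of such $f$. Since $\rho$ has compact support in $\Lambda$, this space contains $\nabla g$ for all $g\in W^{1,5}(\Lambda)$. It is thus invariant under $\Gamma_{\theta,t}$, and $\Gamma_{\theta,t}+\zeta^2$ is invertible on it.

Given $g$ and $\epsilon>0$, choose $f\in C_c^\infty(\Lambda)$ with $\|(\Gamma_{\theta,t}+\zeta^2)\nabla f-\nabla g\|\leq\epsilon$. By \eqref{iso} and \eqref{int},
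$$
\limsup_{R\to\infty}\big\|Jf-(K^2+\zeta^2)^{-1}Jg\big\|\leq\epsilon\zeta^{-2}\,.
$$
Now $\cR(g,\zeta)=\langle Jg|(K^2+\zeta^2)^{-1}|Jg\rangle$, and $\re\langle Jg|Jf\rangle\to(\nabla g,\nabla f)$ by polarization. Letting $\epsilon\to0$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm}: The Energy}\label{sec:en}

The variance of $X(g)$ involves $\cR(g,\zeta)$ down to $\zeta=0$, as well as transitions between degenerate ground states. Lemma~\ref{lem:resp} controls neither. We therefore connect the two energies by a path along which the static response is automatically bounded.

For normalized $\Phi\in\cH$ and $0\leq t\leq1$, let
$$
\cF_t(\Phi)=\langle\Phi|H_R|\Phi\rangle+\frac t2\sum_{\alpha\in\cI_1}\Var_\Phi X_\alpha\,.
$$
Let $w_1(t)$ be the minimum of $\cF_t$ over all states, and $w_0(t)$ its minimum over product states. Both minima are attained, by the compact embedding of the form domain in $\cH$. In a product state $X(f_\beta)$ and $X(g_\beta)$ are independent, so the sum over $\cI_1$ equals the sum over $\cI_0$.

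Clearly $w_1(0)=E(R)$ and $w_0(0)=E^{\rm prod}(R)$. At $t=1$ the covariances between the bodies cancel, and \eqref{fact} gives
$$
\cF_1(\Phi)=\sum_a\langle H^{(a)}\rangle_\Phi+\sum_\beta\langle X(f_\beta)\rangle_\Phi\langle X(g_\beta)\rangle_\Phi+\frac12\sum_{\alpha\in\cI_0}\Var_\Phi X_\alpha\,.
$$
This expression depends only on the reduced density matrices of the individual bodies, and it is concave in each of them. We can replace them, one after the other, by the projection onto one of their eigenvectors without increasing it. Hence
\begin{equation}\label{meet}
w_0(1)=w_1(1)\,.
\end{equation}

Fix $\theta\in\{0,1\}$ and $0<t<1$. Let $\Psi$ be a minimizer for $w_\theta(t)$, and put $\widetilde X_\alpha=X_\alpha-\langle X_\alpha\rangle$. The product state of Lemma~\ref{lem:en} shows that $w_\theta(t)\leq CR^3$, and hence $\langle H_R\rangle\leq CR^3$. By \eqref{low} for $H_R$ and \eqref{pt}, $|\langle X_\alpha\rangle|\leq CR^{3/2}$.

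We use that $\Var_\Phi X=\min_{x\in\R}\langle(X-x)^2\rangle_\Phi$. For $\theta=1$, it shows that $\Psi$ is a ground state of
$$
H_R+\frac t2\sum_{\alpha\in\cI_1}\widetilde X_\alpha^2\,.
$$
For $\theta=0$ we vary one factor of $\Psi$ at a time. It follows that $\Psi$ is a ground state of
$$
\sum_aH^{(a)}+\sum_\beta\big(\langle X(g_\beta)\rangle X(f_\beta)+\langle X(f_\beta)\rangle X(g_\beta)\big)+\frac t2\sum_{\alpha\in\cI_0}\widetilde X_\alpha^2\,,
$$
which is a sum of operators on the individual bodies. Up to constants, both operators are of the form \eqref{defH}, so Lemma~\ref{lem:resp} applies.

By the same minimality, replacing one of the $\widetilde X_\alpha$, $\alpha\in\cI_\theta$, by $\widetilde X_\alpha-s$ cannot lower the ground state energy. That is,
$$
K-ts\widetilde X_\alpha+\tfrac12ts^2\geq0\qquad\text{for all }s\in\R\,.
$$
We evaluate this in $\Psi+s\Phi$, divide by $s^2$ and let $s\to0$, to obtain
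$$
\langle\Phi|K|\Phi\rangle-2t\re\langle\Phi|\widetilde X_\alpha\Psi\rangle+\tfrac12t\geq0\,.
$$
The choice $\Phi=t(K+\epsilon)^{-1}\widetilde X_\alpha\Psi$ gives
$$
\big\langle\widetilde X_\alpha\Psi\big|(K+\epsilon)^{-1}\big|\widetilde X_\alpha\Psi\big\rangle\leq\frac1{2t}\qquad\text{for all }\epsilon>0\,.
$$
This has two consequences. First, $\cR(e_\alpha,\zeta)\leq1/t$. Together with the equality in \eqref{iso}, this shows that $\cR(e_\alpha,\zeta)$ is bounded by \eqref{dom}, uniformly in $R$. Second, $\widetilde X_\alpha\Psi$ is orthogonal to the kernel of $K$. Since $\int_0^\infty2\omega(\omega^2+\zeta^2)^{-1}d\zeta=\pi$ for $\omega>0$, we conclude that
$$
\Var_\Psi X_\alpha=\frac1\pi\int_0^\infty\cR(e_\alpha,\zeta)\,d\zeta\,.
$$

For fixed $R$, the function $w_\theta$ is a minimum of affine functions with bounded slopes. It is thus concave and Lipschitz on $[0,1]$, and wherever it is differentiable,
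$$
w_\theta'(t)=\frac12\sum_{\alpha\in\cI_\theta}\Var_\Psi X_\alpha=\frac1{2\pi}\sum_{\alpha\in\cI_\theta}\int_0^\infty\cR(e_\alpha,\zeta)\,d\zeta\,.
$$
Take any sequence $R\to\infty$. For almost every $t$, this formula holds along the whole sequence. We integrate it over $t$ and apply Lemma~\ref{lem:resp} and dominated convergence, with the majorant \eqref{dom}. By \eqref{tr},
$$
w_\theta(1)-w_\theta(0)\;\longrightarrow\;\frac12\Tr\big(\Gamma_{\theta,1}^{1/2}-\Omega_\theta\big)\,.
$$
Finally, \eqref{meet} and $\Gamma_{0,1}=\Gamma_{1,1}$ yield
$$
E(R)-E^{\rm prod}(R)=\big(w_0(1)-w_0(0)\big)-\big(w_1(1)-w_1(0)\big)\;\longrightarrow\;\frac12\Tr\,(\Omega-\Omega_0)\,,
$$
which is the statement of Theorem~\ref{thm}.

\begin{thebibliography}{20}

\bibitem{AS} I. Anapolitanos, I.M. Sigal, {\it Long-Range Behavior of the van der Waals Force}, Commun. Pure Appl. Math. {\bf 70}, 1633--1671 (2017).

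\bibitem{Ben} N. Benedikter, {\it Bosonic Collective Excitations in Fermi Gases}, arXiv:1910.08190.

\bibitem{BNPSS} N. Benedikter, P.T. Nam, M. Porta, B. Schlein, R. Seiringer, {\it Correlation Energy of a Weakly Interacting Fermi Gas}, Invent. Math. {\bf 225}, 885--979 (2021).

\bibitem{Bjr} N.N. Bogolubov, Jr., {\it On Model Dynamical Systems in Statistical Mechanics}, Physica {\bf 32}, 933--944 (1966).

\bibitem{BM} P.R. Buenzli, Ph.A. Martin, {\it Microscopic Theory of the Casimir Force at Thermal Equilibrium: Large-Separation Asymptotics}, Phys. Rev. E {\bf 77}, 011114 (2008).

\bibitem{CHN1} M.R. Christiansen, C. Hainzl, P.T. Nam, {\it The Random Phase Approximation for Interacting Fermi Gases in the Mean-Field Regime}, arXiv:2106.11161.

\bibitem{CHN2} M.R. Christiansen, C. Hainzl, P.T. Nam, {\it On the Effective Quasi-Bosonic Hamiltonian of the Electron Gas: Collective Excitations and Plasmon Modes}, arXiv:2206.13073.

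\bibitem{KNS} N.G. van Kampen, B.R.A. Nijboer, K. Schram, {\it On the Macroscopic Theory of Van der Waals Forces}, Phys. Lett. A {\bf 26}, 307--308 (1968).

\bibitem{LP} D.C. Langreth, J.P. Perdew, {\it The Exchange-Correlation Energy of a Metallic Surface}, Solid State Commun. {\bf 17}, 1425--1429 (1975).

\bibitem{L} E.H. Lieb, {\it Variational Principle for Many-Fermion Systems}, Phys. Rev. Lett. {\bf 46}, 457--459 (1981).

\bibitem{LT1} E.H. Lieb, W.E. Thirring, {\it Bound for the Kinetic Energy of Fermions Which Proves the Stability of Matter}, Phys. Rev. Lett. {\bf 35}, 687--689 (1975).

\bibitem{LT2} E.H. Lieb, W.E. Thirring, {\it Universal Nature of van der Waals Forces for Coulomb Systems}, Phys. Rev. A {\bf 34}, 40--46 (1986).

\bibitem{Lif} E.M. Lifshitz, {\it The Theory of Molecular Attractive Forces between Solids}, Sov. Phys. JETP {\bf 2}, 73--83 (1956).

\bibitem{MS} J.D. Morgan III, B. Simon, {\it Behavior of Molecular Potential Energy Curves for Large Nuclear Separations}, Int. J. Quantum Chem. {\bf 17}, 1143--1166 (1980).

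\bibitem{NY} T.T. Nguyen, C. You, {\it Plasmons for the Hartree Equations with Coulomb Interaction}, Probab. Math. Phys. {\bf 6}, 913--960 (2025).

\bibitem{PB} D. Pines, D. Bohm, {\it A Collective Description of Electron Interactions: II}, Phys. Rev. {\bf 85}, 338--353 (1952).

\bibitem{RN} M.J. Renne, B.R.A. Nijboer, {\it Microscopic Derivation of Macroscopic Van der Waals Forces}, Chem. Phys. Lett. {\bf 1}, 317--320 (1967).

\bibitem{S} R. Seiringer, {\it The Excitation Spectrum for Weakly Interacting Bosons}, Commun. Math. Phys. {\bf 306}, 565--578 (2011).

\bibitem{Ser} S. Serfaty, {\it Mean Field Limit for Coulomb-Type Flows}, Duke Math. J. {\bf 169}, 2887--2935 (2020).

\bibitem{Th} E. Thoma, {\it Overcrowding and Separation Estimates for the Coulomb Gas}, arXiv:2210.05902.

\end{thebibliography}
\end{document}
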